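\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\F}{\mathbf F}
\newcommand{\Qb}{\overline{\mathbf Q}}
\newcommand{\Qpb}{\overline{\mathbf Q}_p}
\newcommand{\Gm}{\mathbf G_m}
\newcommand{\bB}{\mathbf B}
\newcommand{\bU}{\mathbf U}
\newcommand{\bT}{\mathbf T}
\newcommand{\EE}{\mathbb E}
\newcommand{\co}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Ainf}{A_{\mathrm{inf}}}
\newcommand{\ep}{\epsilon}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\inv}{inv}
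\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rank}

\theoremstyle{plain}
\newtheorem{BigThm}{Theorem}
\newtheorem{BigCor}[BigThm]{Corollary}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\renewcommand{\theBigThm}{\Alph{BigThm}}
\numberwithin{equation}{section}

\begin{document}
\title[CM abelian varieties in $\Z_p$-extensions]
{Mordell--Weil ranks of CM abelian varieties in $\Z_p$-extensions
at arbitrary primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the growth of the Mordell--Weil rank of a CM abelian variety
along a $\Z_p$-extension of an arbitrary number field, with no
hypothesis on $p$ or on the reduction at $p$. In every $\Z_p$-extension
of algebraic type, and in all others outside a set of measure zero, the
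rank can grow only through factors with real multiplication, each of
rank one. The main tool is a substitute for the plus/minus local
conditions which exists in every $\Z_p$-extension of every $p$-adic
field.
\end{abstract}

\maketitle


\section{Introduction}


Let $A$ be an abelian variety over a number field $F$, and let
$F_\infty=\bigcup F_n$ be a $\Z_p$-extension of $F$. Following Mazur
\cite{Ma72}, \cite{Ma83}, one expects the rank of $A(F_n)$ to grow only
when the signs of functional equations force it to, and then no faster
than they require. The basic example is an elliptic curve $E/\Q$ with
complex multiplication by an imaginary quadratic field $K$, taken in the
anticyclotomic $\Z_p$-extension $D_\infty=\bigcup D_n$ of $K$. If $p>3$
is an inert prime of good reduction then the signs alternate with $n$,
and Greenberg found (see \cite{Gr83} and \cite[\S1]{Gr01}) that
\begin{equation}\label{E:greenberg}
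\dim_K \bigl(E(D_n)\otimes\Q\bigr)
=e+\sum_{1\le j\le n,\ (-1)^j=w}\phi(p^j)\qquad(n\gg0),
\end{equation}
where $w$ is the root number of $E/\Q$ and $e$ is a constant. Agboola
and Howard \cite{AH2} proved the same formula for Selmer coranks, using
the plus/minus local conditions of Rubin \cite{Ru} and Kobayashi
\cite{Ko}. Rubin's conjecture on these conditions has since been proved
by Burungale, Kobayashi and Ota \cite{BKO} (see \cite{BKe} for $p=2$),
and there is now an analogous theory at ramified primes \cite{BKNO}.
The global results in this circle of ideas depend on elliptic units or
Heegner points, and on Rohrlich's nonvanishing theorem \cite{Ro}. Over a
general number field none of these is available. We refer to \cite{Li}
for other recent work on Mazur's conjecture.

In this paper we treat all CM abelian varieties, over all number fields
and at all primes. Fix an embedding $\Qb\subset\Qpb$. By class field
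theory, a continuous homomorphism $\ell:G_F\to\Qpb$ may be viewed as a
function on ideles, and on the units at $p$ it has the form
\begin{equation}\label{E:slopes}
u\longmapsto\sum_{\sigma:F\to\Qb}a_\sigma\log\sigma(u),
\qquad a_\sigma\in\Qpb.
\end{equation}
We call $\ell$ \emph{algebraic} if every $a_\sigma$ lies in $\Qb$, and
we call a $\Z_p$-extension algebraic if it is cut out by such an $\ell$.
This property is preserved by finite base change. Cyclotomic
$\Z_p$-extensions are algebraic, and so is $D_\infty$. Taking
$a_\sigma=\sigma(a)$ with $a\in F$, one sees that algebraic extensions
are dense among the $\Z_p$-extensions of an imaginary quadratic field,
and among the anticyclotomic $\Z_p$-extensions of any CM field. We call
the extension cut out by $\ell$ \emph{dihedral} if there is a
$\sigma\in G_\Q$ with $\ell(\sigma^{-1}g\sigma)=-\ell(g)$ for all $g$ in
an open subgroup of $G_F$.

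The group $A(F_n)$ is the group of rational points of the Weil
restriction $\Res_{F_n/\Q}A$, and our main result describes it one
simple factor at a time.

\begin{BigThm}\label{T:A}
Let $A$ be an abelian variety over a number field $F$ which has complex
multiplication over $\Qb$. Let $p$ be any prime, and let $F_\infty/F$ be
an algebraic $\Z_p$-extension.

(i) Apart from finitely many isogeny classes, every $\Q$-simple factor
$B$ of the varieties $\Res_{F_n/\Q}A$, $n\ge0$, has the following
property: either $B(\Q)$ is finite, or $\End_\Q(B)\otimes\Q$ is a
totally real field over which $B(\Q)\otimes\Q$ has dimension one.

(ii) If $F_\infty/F$ is not dihedral, then the rank of $A(F_n)$ is
bounded.
\end{BigThm}

The Newton polygon of $A$ is arbitrary here, and $p$ may ramify both in
$F$ and in the field of complex multiplication. The second alternative
in (i) is the least that a sign $-1$ can be expected to force, and
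\eqref{E:greenberg} shows that it can occur infinitely often. We also
obtain information about extensions which are not algebraic.

\begin{BigThm}\label{T:B}
Let $A$ and $p$ be as above, and let $\widetilde F/F$ be a
$\Z_p^d$-extension, with group $\Gamma$, which contains an algebraic
$\Z_p$-extension of $F$. There is a countable union $\cZ$ of proper
subspaces of $\Hom(\Gamma,\Q_p)$ such that the conclusions of Theorem
\ref{T:A} hold for the $\Z_p$-extension cut out by any $\ell\notin\cZ$.

If $\widetilde F$ contains the cyclotomic $\Z_p$-extension, then the
rank of $A$ is bounded in each of these $\Z_p$-extensions, and the rank
of $A$ over the fixed field of $p^n\Gamma$ is $o(p^{dn})$.
\end{BigThm}

Returning to the elliptic curve $E$, we write $c$ for complex
conjugation.

\begin{BigCor}\label{C:C}
Let $p$ be any prime and let $\varrho$ be an irreducible Artin
representation of $G_K$. For all but finitely many finite order
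characters $\chi$ of $\Gal(D_\infty/K)$, the multiplicity of
$\varrho\otimes\chi$ in $(E(\Qb)\otimes\Q)\otimes_K\Qb$ is at most one,
and is zero unless $\varrho^c\cong\varrho^\vee$. In particular, if $F/K$
is a finite Galois extension with $F\cap F^c=K$, then
$E(FD_\infty)/E(D_\infty)$ has finite rank.
\end{BigCor}

Thus, for such $F$, the formula \eqref{E:greenberg} remains true over
$FD_n$ with a different constant $e$.

The proof shows that new points in high layers are isotropic for a
$p$-adic height pairing, and then uses transcendence theory to see when
this can happen. At ordinary primes, the relation between rank growth
and degenerate heights goes back to Mazur--Tate \cite{MT}, Perrin-Riou
\cite{PR} and Schneider \cite{Sc}. Our cohomological treatment of
heights follows Nekov\'a\v r \cite{Ne}. The idea of proving by
transcendence that $p$-adic heights on CM elliptic curves are nonzero is
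due to Bertrand \cite{Be}, and Rubin applied it in the anticyclotomic
tower in the appendix to \cite{AH1}. The isotropy that survives is of
the kind found by Jacquinot and Ribet \cite{JR}.

At a nonordinary prime the local points do not form a family over the
Iwasawa algebra. Theorem \ref{T:local} shows that they do form a family
over a finite cover of an annulus at the boundary of the space of
characters. Its proof combines Tate's estimates \cite{Ta} with a variant
of the overconvergent rings of Cherbonnier and Colmez \cite{CC}.

Our results are upper bounds, and they concern rational points only. We
obtain no bound on Tate--Shafarevich groups, and we do not show that the
choice between the two alternatives in Theorem \ref{T:A}(i) is made by
the root number. We also do not know how to remove the set $\cZ$ from
Theorem \ref{T:B}. What is lacking there is a version of Theorem
\ref{T:indep} with transcendental coefficients.


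\section{Local conditions}\label{S:local}


Throughout the paper we take $\log p=0$, and `almost all' means `all but
finitely many'. Galois representations are finite dimensional over
$\Qpb$. Continuous cohomology is computed over a finite extension of
$\Q_p$ over which the coefficients are defined, and scalars are then
extended.

In this section and the next, $K$ denotes a finite extension of $\Q_p$,
and $C$ is the completion of an algebraic closure $\overline K$. We
normalise local class field theory so that $\inv(m\cup u)=m(u)$ for
$m\in\Hom(G_K,\Qpb)$ and $u\in K^\times$. For an embedding
$\sigma:K\to\Qpb$, let $\ell_\sigma\in\Hom(G_K,\Qpb)$ correspond to
$\log\circ\,\sigma$. If $W$ is a representation of $G_K$, put
$$
W[m]=W\otimes\Qpb[\ep]/(\ep^2),
\quad\text{with $g$ acting as }(1+\ep\, m(g))g.
$$

Let $C^\flat$ be the tilt of $C$, and let $\bU$ be the $\Q_p$-Banach
space $1+\mathfrak m_{C^\flat}$. The map $x\mapsto\log x^\sharp$ gives
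an exact sequence
\begin{equation}\label{E:fund}
0\to\Q_p(1)\to\bU\to C\to0,
\end{equation}
and hence a connecting map
$\delta:H^0(K,C\otimes_{\Q_p}W(-1))\to H^1(K,W)$. We have
$C\otimes_{\Q_p}W=\bigoplus_\sigma C\otimes_{K,\sigma}W$. Define
$$
H^1_\sigma(K,W)=\delta\bigl(H^0(K,C\otimes_{K,\sigma}W(-1))\bigr),
$$
and let $\rho_\sigma:H^1(K,W)\to H^1(K,C\otimes_{K,\sigma}W)$ be the
natural map.

\begin{Lem}\label{L:HT}
(i) If $\tau\ne\sigma$ then $\rho_\sigma$ kills $H^1_\tau(K,W)$.

(ii) For any equivariant pairing $W'\times W\to\Qpb(1)$, the space
$H^1_\sigma(K,W')$ is orthogonal to the kernel of $\rho_\sigma$ on
$H^1(K,W)$.

(iii) If $m$ is a linear combination of unramified homomorphisms and of
the $\ell_\tau$ with $\tau\ne\sigma$, then
$H^1_\sigma(K,W[m])\to H^1_\sigma(K,W)$ is surjective.

(iv) If $G/K$ is a semi-abelian variety with potentially good reduction,
then the exponential of $G$, followed by the Kummer map, takes
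$\Lie(G)\otimes_{K,\sigma}\Qpb$ into $H^1_\sigma(K,V_pG\otimes\Qpb)$.
\end{Lem}

\begin{proof}
The sequence \eqref{E:fund} maps to the $K$-linear sequence
$$
0\to C(1)\to B_{\mathrm{dR}}^+/t^2\to C\to0,
$$
and this gives (i). Part (ii) follows from the identity
$\delta(e)\cup x=\delta(e\cup x)$. In (iii), the image of $m$ in
$H^1(K,C\otimes_{K,\sigma}\Qpb)$ is zero by Tate's theorem on
Lubin--Tate characters \cite[Appendix to Chapter III]{Se}, and so
$C\otimes_{K,\sigma}W[m]\to C\otimes_{K,\sigma}W$ has an equivariant
section. It is enough to prove (iv) after a finite extension, so we may
assume that $G$ has good reduction. The map in question is then the
Bloch--Kato exponential, under a $K$-linear identification of tangent
spaces \cite[Example 3.10.1]{BK}. For Hodge--Tate weights $0$ and $1$
that exponential is $\delta$.
\end{proof}

Set $\Lambda=\Z_p[[T]]$ and $\partial=(1+T)\,d/dT$. For an integer
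$c\ge1$, let $R_c^+$ be the $T$-adic completion of $\Lambda[p/T^c]$, and
put $R_c=R_c^+[1/p]$. The quotient $R_c^+/T$ is a polynomial ring over
$\F_p$ in the variable $p/T^c$. Hence $R_c^+$ is a noetherian domain of
dimension two, all of whose maximal ideals contain $T$, and $R_c$ is a
noetherian domain of dimension one. The derivation $\partial$ acts on
$R_c$, and elements of $R_c$ can be evaluated at $T=\xi-1$ for almost
all $\xi\in\mu_{p^\infty}(\Qpb)$.

\begin{Def}
A \emph{chart} is a finite \'etale algebra $R$ over some $R_c$, together
with homomorphisms $s_\xi:R\to\Qpb$, given for almost all $\xi$, which
extend evaluation at $T=\xi-1$. The derivation $\partial$ extends
uniquely to $R$, and we define a ring homomorphism
$$
\tilde s_\xi=s_\xi+\ep\, s_\xi\circ\partial:R\to\Qpb[\ep]/(\ep^2).
$$
\end{Def}

Finitely many charts always map to a common one: base change them to the
same $R_c$ and take their tensor product.

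\begin{Lem}\label{L:generic}
Let $\kappa$ be a map of finitely generated modules over a chart $R$.
For almost all $\xi$, the kernel of $\kappa\otimes_{R,s_\xi}\Qpb$ is
spanned by the image of $\ker\kappa$.
\end{Lem}

\begin{proof}
The ring $R$ is reduced, noetherian and one-dimensional. So the target
and the cokernel of $\kappa$ are locally free away from finitely many
maximal ideals, and away from these the kernel commutes with base
change. Each maximal ideal is the kernel of only finitely many $s_\xi$.
\end{proof}

Now fix a continuous homomorphism $\ell:G_K\to\Z_p$, and a
representation $V=\bT\otimes_\co\Qpb$, where $\co\subset\Qpb$ is the
ring of integers of a finite extension of $\Q_p$ and $\bT$ is a stable
lattice. Put
$$
\Psi=(1+T)^\ell,\qquad
\cH=H^1(K,\bT\otimes_{\Z_p}\Lambda(\Psi)),\qquad
V_\xi=V\otimes\xi^\ell.
$$
If $R$ is a chart then so is $\co\otimes_{\Z_p}R$, and
$\cH\otimes_\Lambda R$ is a finitely generated module over it. There are
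specialisation maps
$$
s_\xi:\cH\otimes_\Lambda R\to H^1(K,V_\xi),\qquad
\tilde s_\xi:\cH\otimes_\Lambda R\to H^1(K,V_\xi[\ell]).
$$
As $H^2(K,\bT\otimes\Lambda(\Psi))$ is finitely generated, the first of
these identifies the fibre of $\cH\otimes R$ at $s_\xi$ with
$H^1(K,V_\xi)$ for almost all $\xi$. The same remarks apply to global
cohomology with restricted ramification.

\begin{Thm}\label{T:local}
Fix $\sigma:K\to\Qpb$. There exist a chart $R$, an
$\co\otimes R$-submodule $\cN\subset\cH\otimes_\Lambda R$, a finite
extension $L/K$ and, for almost all $\xi$, a $\Qpb$-algebra $\bB_\xi$
with an action of $G_L$, such that the natural maps
$$
\nu_\xi:H^1(K,W)\to H^1(L,W\otimes\bB_\xi)
$$
have the following properties.

(i) For every representation $W$ of $G_K$,
$$
\sum_{\tau\ne\sigma}H^1_\tau(K,W)\subset\ker\nu_\xi\subset\ker\rho_\sigma.
$$

(ii) The kernel of $\nu_\xi$ on $H^1(K,V_\xi)$ is spanned by
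$s_\xi(\cN)$, and its kernel on $H^1(K,V_\xi[\ell])$ contains
$\tilde s_\xi(\cN)$.

(iii) If $\ell$ is ramified, then $H^0(L,V_\xi\otimes\bB_\xi)=0$.
\end{Thm}

\begin{Rem}
Suppose that $K/\Q_p$ is unramified quadratic, $\ell$ is ramified, and
$V$ is a Lubin--Tate character with weight zero at $\sigma$. For
$W=V_\xi$, both ends of the chain in (i) equal $H^1_f(K,V_\xi)$. In the
construction below one may take $R=R_c\otimes_{\Q_p}K$, and the
restriction of $s_\xi$ to $K$ then depends on the parity of $n$, where
$p^n$ is the order of $\xi$. This is how the plus/minus dichotomy
appears in our setting.
\end{Rem}

\begin{proof}[Proof of Theorem \ref{T:local} when $\ell$ is unramified]
We may assume that $\co[1/p]$ contains $\sigma(K)$, at the cost of
extending the scalars of the chart. Take $R=R_1$, $L=K$ and
$\bB_\xi=C\otimes_{K,\sigma}\Qpb$. Then $\nu_\xi=\rho_\sigma$, and (i)
is Lemma \ref{L:HT}(i).

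The space $I=H^1(K,C\otimes_{K,\sigma}\bT[1/p])$ is finite dimensional
by \cite{Ta} and \cite{Sen}. Hence the coboundaries are closed, and the
map from cocycles to $I$ is bounded. Since $\Psi$ is unramified, there
is a unit $\eta\in W(\overline\F_p)[[T]]$ with $g\eta=\Psi(g)\eta$ for
all $g\in G_K$. If $z$ is a cocycle representing a class in $\cH$, then
$\eta z=\sum z_jT^j$, where the $z_j$ are cocycles with values in
$\co_C\otimes\bT$. Sending $z$ to $\sum[z_j]T^j$ defines an
$\co[[T]]$-linear map $\kappa:\cH\to I\otimes_{\Z_p}\Lambda$. The
specialisations of $\eta$ identify $s_\xi(\kappa z)$ with
$\rho_\sigma(s_\xi z)$, and $\tilde s_\xi(\kappa z)$ with
$\rho_\sigma(\tilde s_\xi z)$. So (ii) holds for
$\cN=\ker(\kappa\otimes R)$, by Lemma \ref{L:generic}.
\end{proof}


\section{A period ring}\label{S:ring}


In this section we prove Theorem \ref{T:local} for ramified $\ell$. Fix
a compatible system of primitive roots of unity $\zeta_{p^n}\in
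\overline K$, and normalise the absolute value by $|p|=1/p$. We begin
with the estimate on which the construction depends.

\begin{Lem}\label{L:tate}
Let $r,N\ge2$, and put $\zeta=\zeta_{p^r}$ and
$\overline T=\zeta(1+(\zeta-1)^NY)-1$, where $Y$ is a variable. Let
$L/K(\zeta)$ be finite, and let $L_\infty/L$ be the $\Z_p$-extension cut
out by $\ell$. After replacing $L$ by a sufficiently high layer of
$L_\infty$, the following holds for every isomorphism
$\ell':\Gal(L_\infty/L)\to\Z_p$. Let $\cM$ be $(\co_C/p)[Y]$, with the
action of $G_L$ on coefficients twisted by $(1+\overline T)^{\ell'}$.
Then $\overline T^{N+3}H^0(L,\cM)$ is zero and
$\overline T^{N+3}H^1(L,\cM)$ is finite.
\end{Lem}

\begin{proof}
Write $L_j$ for the layers of $L_\infty/L$, and $\gamma$ for the element
with $\ell'(\gamma)=1$. Choose $\alpha>0$ with
$\alpha+1/\phi(p^{r+1})<1/\phi(p^r)$. By \cite[\S3.1]{Ta}, the different
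of $L_{j+1}/L_j$ has valuation $1+O(p^{-j})$. After replacing $L$ we may
therefore assume that $L_\infty/L$ is totally ramified, that the
normalised traces $\tr_j:\widehat L_\infty\to L_j$ have norm at most
$p^\alpha$, and that the ramification break $i$ of $L_1/L$ satisfies
$(p-1)i\ge(1-\alpha)p\,e(L/\Q_p)$. As $i$ is also the first break of
$L_j/L$, we have
\begin{equation}\label{E:break}
\|\gamma-1\|\le p^{-(1-\alpha)/\phi(p^j)}\quad\text{on }L_j.
\end{equation}

The field $\widehat L_\infty$ is the completed direct sum of the
eigenlines $Lw$ of $\gamma$ on $L_r$ and of the spaces
$L_j^0=L_j\cap\ker\tr_{j-1}$ with $j>r$. The projections are
$x\mapsto w\tr_0(x/w)$ and $\tr_j-\tr_{j-1}$, and they have norm at most
$p^\alpha\le|\zeta-1|^{-1}$. We study the operator
$$
D=(1+\overline T)\gamma-1=(\gamma-1)+\overline T\gamma
$$
on the Tate algebra $\widehat L_\infty\langle Y\rangle$, one summand at
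a time.

The $p^j$-th cyclotomic polynomial in $\gamma$ kills $L_j^0$, so on this
space $p$ is the product of $(\gamma-1)^{\phi(p^j)}$ and an element of
$\Z_p[\gamma]$. With \eqref{E:break} this gives
$$
\|(\gamma-1)^{-1}\|\le p\,\|\gamma-1\|^{\phi(p^j)-1}
\le p^{\alpha+1/\phi(p^j)}<|\zeta-1|^{-1}=\|\overline T\|^{-1}.
$$
Hence $D$ is invertible on $L_j^0\langle Y\rangle$, with inverse of norm
at most $|\zeta-1|^{-1}$. If $\gamma w=\zeta'w$, then $D$ acts on
$Lw\langle Y\rangle$ as multiplication by
$(\zeta'\zeta-1)+\zeta'\zeta(\zeta-1)^NY$. This polynomial is a constant
of absolute value at least $|\zeta-1|^N$, times either a unit of norm
one or a polynomial $Y-y_0$ with $|y_0|\le1$. Adding up the summands, we
find that for every $f\in\widehat L_\infty\langle Y\rangle$ we have
$\|Df\|\ge|\zeta-1|^{N+1}\|f\|$, and that we can write
$$
(\zeta-1)^{N+1}f=Df_1+f_2,\qquad f_2\in L_r,\qquad
\|f_1\|,\|f_2\|\le\|f\|.
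$$
So on $(\co_{L_\infty}/p)[Y]$, the element $(\zeta-1)^{N+1}$ kills the
kernel of $D$, and it takes the cokernel of $D$ into the image of the
finite group $\co_{L_r}/p$.

By \cite[\S3.2, Proposition 9]{Ta}, the element $\zeta-1$ kills both
$H^1(L_\infty,\co_C/p)$ and the cokernel of the inclusion
$\co_{L_\infty}/p\to H^0(L_\infty,\co_C/p)$. The lemma now follows by
inflation and restriction, because $\overline T$ is $\zeta-1$ times a
unit of $(\co_L/p)[Y]$.
\end{proof}

Put $\zeta^\flat=(1,\zeta_p,\zeta_{p^2},\dots)\in C^\flat$ and
$\varpi=\zeta^\flat-1$. By the theory of the field of norms \cite{Wi},
there is a root $b\in\co_{C^\flat}$ of a monic separable polynomial
$\overline P\in\F_p[[\varpi]][U]$ such that every $g\in G_{\Q_p}$ fixing
$\zeta^\flat$ and $b$ lies in $G_K$. By compactness there is an integer
$N_0\ge1$ such that
\begin{equation}\label{E:krasner}
g\zeta^\flat\equiv\zeta^\flat\ \text{ and }\ gb\equiv b
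\pmod{\varpi^{N_0}}\quad\Longrightarrow\quad g\in G_K.
\end{equation}
Enlarge $N_0$ so that the discriminant of $\overline P$ divides
$\varpi^{N_0}$. Put $N=2N_0+1$, choose $r$ with $p^{r-1}>N+3$, and set
$$
c=p^r,\qquad q=\phi(p^r),\qquad\text{so that }N+3<q<c-N.
$$
Choose a finite extension $L/K(\zeta_{p^r})$ such that $G_L$ fixes $b$
modulo $\varpi^{N_0+1}$, acts trivially on $\bT/p\bT$, and satisfies the
conclusion of Lemma \ref{L:tate}.

Let $\Ainf=W(\co_{C^\flat})$ and $\mu=[\zeta^\flat]-1$. Let $G_L$ act on
the polynomial ring $\Ainf[1/\mu][T]$, fixing $T$, and define elements
$Y$ and $Z$ of this ring by
$$
1+T=[\zeta^\flat](1+\mu^NY),\qquad p=\mu^cZ.
$$
For $g\in G_L$, the quotient $g\mu/\mu$ is a unit of $\Ainf$, and
$g\mu-\mu\in(p,\mu^c)\Ainf$. It follows that $g$ preserves the subring
$\Ainf[Y,Z]$, and fixes $Y$ and $Z$ modulo $\mu^q$. We define
$$
\bB^+=\text{the $\mu$-adic completion of }\Ainf[Y,Z],\qquad
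\bB=\bB^+[1/p].
$$
The ring $\bB^+$ has no $\mu$-torsion, $T/\mu$ is a unit in it, and it
is an $R_c^+$-algebra. Since $(p,\mu)$ is a regular sequence, the only
relation between $Y$ and $Z$ over $\Ainf$ is $\mu^cZ=p$. The map
$x\mapsto(x^{1/p^r})^\sharp$ identifies $\co_{C^\flat}/\varpi^q$ with
$\co_C/p$, and so we get an equivariant isomorphism
\begin{equation}\label{E:modq}
\bB^+/T^q\cong(\co_C/p)[Y,Z],\qquad T\mapsto\overline T,\qquad
p/T^c\mapsto Z.
\end{equation}
The last formula holds because $(T/\mu)^{p^r}\equiv1$ modulo
$(p,\mu^c)$. The derivation
$\partial=(1+T)[\zeta^\flat]^{-1}\mu^{-N}d/dY$ acts on $\bB$ and
commutes with $G_L$.

Lift $\overline P$, with $T$ in place of $\varpi$, to a monic polynomial
$P\in\Lambda[U]$. As $c>N_0$, its discriminant is a unit of $R_c$, and
so $R'=R_c[U]/(P)$ is finite \'etale over $R_c$. In $\bB^+$ we have
$P([b])\equiv0$ modulo $T^N$, while $P'([b])$ divides $T^{N_0}$. By
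Hensel's lemma, $P$ has a unique root $u\in\bB^+$ with
\begin{equation}\label{E:root}
u\equiv[b]\pmod{T^{N_0+1}}.
\end{equation}
By uniqueness $u$ is fixed by $G_L$. Thus $U\mapsto u$ defines a
homomorphism $R'\to\bB^{G_L}$, and it commutes with $\partial$ because
$R'/R_c$ is \'etale.

Let $\Phi_n$ be the $p^n$-th cyclotomic polynomial, and assume from now
on that $\phi(p^n)\ge c+q$. We have
\begin{equation}\label{E:eis}
\Phi_j(1+T)\in T^{\phi(p^j)}+p\Lambda^\times\qquad(j\ge1),
\end{equation}
and so $\Phi_n(1+T)/T^c$ is congruent modulo $T^q$ to a unit times $Z$.
Multiplication by this element is therefore an isometry of $\bB^+$ for
the $T$-adic norm. The quotient $\bB_n^+$ of $\bB^+$ by it is
$T$-adically complete, has no $T$-torsion, and satisfies
$\bB_n^+/T^q\cong(\co_C/p)[Y]$. The ring
$\bB_n=\bB_n^+[1/p]=\bB/\Phi_n(1+T)$ is a $\Q_p$-Banach algebra.

\begin{Prop}\label{P:finite}
Let $\ell'$ be as in Lemma \ref{L:tate} and put $\Psi'=(1+T)^{\ell'}$.
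Then
$$
H=H^1(L,\bT\otimes_{\Z_p}\bB^+(\Psi'))[1/p]
$$
is a finitely generated $R_c$-module. Moreover $H/\Phi_n(1+T)H$ injects
into $H^1(L,\bT\otimes\bB_n(\Psi'))$, and
$H^0(L,\bT\otimes\bB_n(\Psi'))=0$.
\end{Prop}

\begin{proof}
By \eqref{E:modq}, the reduction of $\bT\otimes\bB^+(\Psi')$ modulo
$T^q$ is a finite direct sum of copies of $\cM[Z]$. By Lemma
\ref{L:tate}, the product of $T^{N+3}$ and its $H^1$ is finitely
generated over the noetherian ring $R_c^+$. Hence there are cocycles
$z_1,\dots,z_m$ with values in $\bT\otimes\bB^+(\Psi')$ such that every
cocycle $z$ with values in this module satisfies
$$
T^{N+3}z=\sum\lambda_iz_i+df+T^qz'
$$
for some $\lambda_i\in R_c^+$, some $f\in\bT\otimes\bB^+$ and another
such cocycle $z'$. Apply the same relation to $z'$, and continue. Since
$q>N+3$, the process converges $T$-adically, and it shows that the $z_i$
generate $H$.

The injectivity follows from the long exact sequence for multiplication
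by $\Phi_n(1+T)/T^c$. Finally, let $f\in\bT\otimes\bB_n^+(\Psi')$ be
invariant. By Lemma \ref{L:tate}, $T^{N+3}f$ is divisible by $T^q$. So
$f$ is $T$ times another invariant element, and repeating this gives
$f=0$.
\end{proof}

Let $\theta_n:\Ainf\to\co_C$ be the homomorphism with
$\theta_n([x])=(x^{1/p^n})^\sharp$. Its kernel is generated by
$d_n=\Phi_n([\zeta^\flat])$. By \eqref{E:eis}, $d_n$ is not a zero
divisor in $\bB$, and setting $d_n/\mu^c=0$ eliminates the variable $Z$.
Thus
$$
\bB/d_n=C\langle Y\rangle,\qquad
1+T=\zeta_{p^n}\bigl(1+(\zeta_{p^n}-1)^NY\bigr).
$$
As $\Phi_n(1+T)$ is nonzero in this domain, $d_n$ is not a zero divisor
in $\bB_n$ either. The ring $\bB_n/d_n$ is a product of copies of $C$,
one for each primitive $p^n$-th root of unity congruent to $\zeta_{p^n}$
modulo $(\zeta_{p^n}-1)^N$. Each factor gives a homomorphism
$R'\to\overline K$. Let $\mathcal S_n$ be the set of these, and let
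$s_n\in\mathcal S_n$ be the one with $s_n(1+T)=\zeta_{p^n}$.

\begin{Prop}\label{P:fibre}
Let $\iota:\overline K\to\Qpb$ be an isomorphism extending $\sigma$.
Then property (i) of Theorem \ref{T:local} holds for the algebra
$\bB_{n,\iota}=\bB\otimes_{R',\iota s_n}\Qpb$.
\end{Prop}

\begin{proof}
Note that $\bB_{n,\iota}$ is a direct factor of
$\bB_n\otimes_{\Q_p}\Qpb$. Suppose that $g\in G_{\Q_p}$ and
$gs_n\in\mathcal S_n$. By \eqref{E:root} and the description of
$\mathcal S_n$, the element $g$ fixes $\theta_n([\zeta^\flat])$ and
$\theta_n([b])$ modulo $(\zeta_{p^n}-1)^{N_0}$. Since $\theta_n$
identifies $\co_{C^\flat}/\varpi^{\phi(p^n)}$ with $\co_C/p$, it follows
from \eqref{E:krasner} that $g\in G_K$. In particular the field
$s_n(R')$ contains $K$. Now
$$
\bB_{n,\iota}/d_n=\prod_{s\in\mathcal S_n}C\otimes_{s,R',\iota s_n}\Qpb
$$
is a $G_L$-stable direct factor of $C\otimes_{\Q_p}\Qpb$. The factor
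indexed by $s$ is nonzero exactly when $s=gs_n$ for some $g$, and then
$g$ fixes $K$. Hence
\begin{equation}\label{E:factor}
\bB_{n,\iota}/d_n=e\cdot(C\otimes_{K,\sigma}\Qpb)
\end{equation}
for a nonzero idempotent $e\in L\otimes_{K,\sigma}\Qpb$.

If $x\in H^1(K,W)$ dies in $H^1(L,W\otimes\bB_{n,\iota})$, then $e$
kills the restriction of $\rho_\sigma(x)$ to $L$. Corestriction gives
$\mathrm{Tr}_{L/K}(e)\rho_\sigma(x)=0$. The trace of $e$ is a positive
integer, so $\rho_\sigma(x)=0$.

For the other inclusion we use the continuous equivariant map
$\bU\to\bB_n$ given by $x\mapsto\log[x]$. Modulo $d_n$ it is $p^{-n}$
times the map $\bU\to C$ of \eqref{E:fund}. We claim that
$t=\log[\zeta^\flat]$ is a unit times $d_n$ in $\bB_n$. For large $m$,
the element $t=p^{-m}\log[\zeta^\flat]^{p^m}$ is a unit times
$$
[\zeta^\flat]^{p^m}-1=\mu\prod_{j=1}^m\Phi_j([\zeta^\flat]).
$$
In $\bB_n^+$, the prime $p$ is a unit times $\mu^{\phi(p^n)}$. So for
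$j\ne n$, \eqref{E:eis} shows that $\Phi_j([\zeta^\flat])$ is a unit
times a power of $\mu$, and is invertible in $\bB_n$. This proves the
claim.

Let $\tau\ne\sigma$ and $w\in H^0(K,C\otimes_{K,\tau}W(-1))$, and lift
$w$ to $\tilde w\in\bU\otimes W(-1)$. By \eqref{E:factor}, the image of
$\tilde w$ in $\bB_{n,\iota}\otimes W(-1)$ vanishes modulo $d_n$. It
therefore lies in $t\bB_{n,\iota}\otimes W(-1)$, which is isomorphic to
$\bB_{n,\iota}\otimes W$ because $t$ is not a zero divisor. Its
coboundary there is the image of the cocycle $g\mapsto(g-1)\tilde w$
representing $\delta(w)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:local} when $\ell$ is ramified]
Write $\ell(G_L)=p^j\Z_p$, and let $a$ run over a finite set of
representatives for $\Z_p^\times$ modulo the image of $G_K$ under the
cyclotomic character. Carry out the construction above with
$\ell'=\ell/(ap^j)$ and with $T_a=(1+T)^{ap^j}-1$ in place of $T$. Then
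$\Psi'=\Psi$ on $G_L$. The extension $\Z_p[[T_a]]\subset\Lambda$ is
finite free, and \'etale after inverting $p$. Base change along it turns
$R_c$ into $R_{cp^j}$, since $T_a$ is a unit times $T^{p^j}$ in both of
the completed rings concerned. Write $R^a$, $\bB^a$ and $H^a$ for the
base changes of $R'$, $\bB$ and $H$. The derivation $\partial$ of
$\Lambda$ extends compatibly to $R^a$ and $\bB^a$. Put $R=\prod_aR^a$,
and let $\cN$ be the kernel of the natural map
$$
\kappa:\cH\otimes_\Lambda R\to\prod_aH^a.
$$

If $\xi$ has order $p^{n+j}$ with $n$ large, we can choose $a$ and an
extension $\iota$ of $\sigma$ with $\iota(\zeta_{p^n})=\xi^{ap^j}$.
Then $\iota s_n$ and $T\mapsto\xi-1$ define a homomorphism
$s_\xi:R\to R^a\to\Qpb$. This makes $R$ a chart. We set
$$
\bB_\xi=\bB^a\otimes_{R^a,s_\xi}\Qpb=\bB_{n,\iota}.
$$

Property (i) is Proposition \ref{P:fibre}, and (iii) follows from
Proposition \ref{P:finite}. The latter also shows that the target of
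$\kappa$ is finitely generated, and that its fibre at $s_\xi$ injects
into $H^1(L,V_\xi\otimes\bB_\xi)$. So Lemma \ref{L:generic} gives the
first half of (ii). An element of $\cN$ is represented by a cocycle
whose restriction to $G_L$ equals $df$ for some $f\in\bT\otimes\bB^a$.
Apply to this equation the equivariant ring homomorphism
$1+\ep\partial:\bB^a\to\bB^a[\ep]/(\ep^2)$, which takes $\Psi$ to
$\Psi\cdot(1+\ep\ell)$, and then map to $\bB_\xi[\ep]/(\ep^2)$. This
gives the second half of (ii).
\end{proof}


\section{Heights}\label{S:heights}


Let $k\subset\Qb$ be a number field. For a number field
$\EE\subset\Qb$, consider the category of $1$-motives over $k$ up to
isogeny \cite[\S10]{De} which carry an action of $\EE$. Passing to the
limit over $\EE$ by Serre's tensor construction, we obtain a
$\Qb$-linear abelian category with Cartier duality $M\mapsto M^\vee$. A
semi-abelian variety $B$ gives an object $B\otimes\Qb$, and we write
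$\Gm$ for $\Gm\otimes\Qb$. If an object $M$ is represented by $M_0$ with
an action of $\EE$, we put
$$
V(M)=V_p(M_0)\otimes_{\EE\otimes\Q_p}\Qpb.
$$
If $G$ is represented by a semi-abelian variety $G_0$, and
$\sigma:k\to\Qb$, we put
$$
G(k)=(G_0(k)\otimes\Q)\otimes_\EE\Qb,\qquad
\Lie_\sigma G=\Lie(G_0)\otimes_{\EE\otimes k,\,1\otimes\sigma}\Qb.
$$
The objects represented by abelian varieties form a semisimple category
$\mathcal A_k$.

We call $X\in\mathcal A_k$ a \emph{line} if $\dim V(X)=1$. A line is
represented by a CM abelian variety, and so has potentially good
reduction everywhere. Put
$$
\Sigma_X=\{\sigma:k\to\Qb\mid\Lie_\sigma X\ne0\}.
$$
The Hodge filtration shows that $\Sigma_{X^\vee}$ is the complement of
$\Sigma_X$. If $\chi$ is a character of the Galois group of a finite
abelian extension $k'/k$, let $X_\chi$ be the summand of $\Res_{k'/k}X$
with $V(X_\chi)=V(X)\otimes\chi$. It is a line, and
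$X(k')=\bigoplus_\chi X_\chi(k)$.

From now on $k$ is Galois over $\Q$, and $\cL\subset\Qpb$ denotes the
$\Qb$-span of $\log k^\times$. For a finite place $v$, let $\pi_v$ be a
uniformiser of $k_v$ if $v\nmid p$, and let $\pi_v=p$ if $v\mid p$.
Suppose that $G$ is an extension of an object of $\mathcal A_k$ by
$\Gm$. Then $G_0(k_v)\otimes\Q$ is the direct sum of $\pi_v\otimes\EE$
and the span of the maximal compact subgroup. The first projection, and
the $p$-adic logarithm of the second, define linear maps
$$
\ord_v:G(k)\to\Qb,\qquad
\log_\sigma:G(k)\to\Lie_\sigma G\otimes_{\Qb}\Qpb.
$$

Let $X$ be a line, $P\in X(k)$ and $Q\in X^\vee(k)$. The point $Q$
classifies an extension $G_Q$ of $X$ by $\Gm$. Choose a lift
$\tilde P\in G_Q(k)$ of $P$. If $\sigma\notin\Sigma_X$ then
$\Lie_\sigma G_Q=\Lie_\sigma\Gm=\Qb$, and we define
$$
t_\sigma(P,Q)=\log_\sigma\tilde P\in\Qpb/\cL.
$$
This does not depend on the lift.

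The lift determines a $1$-motive $M=[\Qb\to G_Q]$, which we call a
\emph{mixed extension} of $X$. Put $W=V(X)$ and $W^*=\Hom(W,\Qpb(1))$.
After choosing a splitting $V(M)=\Qpb(1)\oplus W\oplus\Qpb$, we can
write the Galois action as
\begin{equation}\label{E:mixed}
g(a,w,n)=\bigl(ga+\pair{y(g)}{gw}+nz(g),\ gw+nx(g),\ n\bigr).
\end{equation}
Here $x$ and $y$ are cocycles with values in $W$ and $W^*$, and $(z,x)$
is a Kummer cocycle of $\tilde P$. We write $\pair{\ }{\ }$ for the
pairing between $W$ and $W^*$ in either order. Identify $V(M^\vee)$ with
$\Qpb(1)\oplus W^*\oplus\Qpb$ by means of the pairing
$n'a-\pair{w}{w'}+na'$. It is then given by \eqref{E:mixed} with
$(x,y,z)$ replaced by $(y,x,z^\vee)$, where
$$
z^\vee(g)=\pair{x(g)}{y(g)}-z(g).
$$
With these identifications of the graded pieces, write
$M^\vee=[\Qb\to G']$, and let $\tilde Q\in G'(k)$ be the image of $1$.
Up to signs which depend only on conventions, $G'$ is $G_P$ and
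$\tilde Q$ lifts $Q$.

For $\ell:G_k\to\Qpb$, with local components $\ell_v$ and with
$a_\sigma$ as in \eqref{E:slopes}, we define the \emph{height}
\begin{equation}\label{E:height}
\begin{split}
h_M(\ell)={}&\sum_{\sigma\notin\Sigma_X}a_\sigma\log_\sigma\tilde P
-\sum_{\sigma\in\Sigma_X}a_\sigma\log_\sigma\tilde Q\\
&+\sum_{v\nmid p}\ord_v(\tilde P)\,\ell_v(\pi_v)
-\sum_{v\mid p}\ord_v(\tilde Q)\,\ell_v(\pi_v).
\end{split}
\end{equation}
It is linear in $\ell$. We say that $X$ is \emph{$\ell$-isotropic} if
$h_M(\ell)=0$ for every mixed extension $M$ of $X$.

\begin{Lem}\label{L:modlogs}
If $\ell$ is algebraic then, with a sign depending only on conventions,
$$
h_M(\ell)\equiv\sum_{\sigma\notin\Sigma_X}a_\sigma t_\sigma(P,Q)
\pm\sum_{\sigma\in\Sigma_X}a_\sigma t_\sigma(Q,P)\pmod\cL.
$$
\end{Lem}

\begin{proof}
We need only check that $\ell_v(\pi_v)\in\cL$. For some $j>0$ there is
an $\alpha\in k^\times$ which is a unit away from $v$ and a unit times
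$\pi_v^j$ at $v$. As $\ell$ kills principal ideles, we have
$j\ell_v(\pi_v)=-\sum_\sigma a_\sigma\log\sigma(\alpha)$.
\end{proof}

The next theorem takes the place of a control theorem. It holds in every
$\Z_p$-extension, algebraic or not.

\begin{Thm}\label{T:control}
Let $X$ be a line and let $\ell:G_k\to\Z_p$ be a continuous
homomorphism. For almost all $\xi\in\mu_{p^\infty}$, the twist of $X$ by
$\chi=\xi^\ell$ is $\ell$-isotropic.
\end{Thm}

\begin{proof}
Put $\Sigma=\Sigma_X=\Sigma_{X_\chi}$ and $W=V(X_\chi)$. For
$\sigma\notin\Sigma$, apply Theorem \ref{T:local} to $V(X)$ at the place
$v$ induced by $\sigma$. We obtain a module
$\cN_\sigma\subset\cH_v\otimes R$ and maps $\nu_{\sigma,\xi}$. Property
(ii) of that theorem survives an enlargement of the chart, so we may use
one chart $R$ for all $\sigma$. Let $S$ consist of the places above $p$
and $\infty$ and the bad places of $X$, and consider the map
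$$
\kappa:H^1(G_{k,S},\bT\otimes\Lambda(\Psi))\otimes_\Lambda R
\longrightarrow
\bigoplus_{\sigma\notin\Sigma}(\cH_v\otimes_\Lambda R)/\cN_\sigma.
$$
We discard the finitely many $\xi$ for which Theorem \ref{T:local},
Lemma \ref{L:generic} for $\kappa$, or the identification of the fibres
of these cohomology modules fails.

Let $M$ be a mixed extension of $X_\chi$, with notation as in
\eqref{E:mixed}. By Lemma \ref{L:HT}(iv), at each $v\mid p$ the class of
$x$ lies in $\sum_{\tau\in\Sigma}H^1_\tau(k_v,W)$. So by Theorem
\ref{T:local} it lies in the kernel of the fibre of $\kappa$ at $s_\xi$.
By Lemma \ref{L:generic} it is a linear combination of elements of
$s_\xi(\ker\kappa)$. Applying $\tilde s_\xi$ instead to the same
elements of $\ker\kappa$, we get a global cocycle $\tilde x=x+\ep x'$
with values in $W[\ell]$ such that
\begin{equation}\label{E:lift}
\nu_{\sigma,\xi}(\tilde x)=0\qquad\text{for all }\sigma\notin\Sigma.
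\end{equation}

We next define an obstruction class, over $k$ or over any finite
completion of $k$. Put $U=V(G_Q)$. For a homomorphism $m$ from the
Galois group to $\Qpb$, there is an exact sequence
$$
0\to\Qpb(1)\xrightarrow{\ \ep\ }U[m]\to U\times_WW[m]\to0.
$$
Since $H^0(W)=0$, a class in $H^1(U\times_WW[m])$ is the same as a pair
of classes in $H^1(U)$ and $H^1(W[m])$ with equal images in $H^1(W)$.
Let $\beta_m$ be the connecting map from such pairs to $H^2(\Qpb(1))$.
It kills the pairs that come from $H^1(U[m])$, and on cocycles it is
given by
\begin{equation}\label{E:beta}
\beta_m(\tilde P,\,x+\ep x')=m\cup z+(my)\cup x+y\cup x'.
\end{equation}
In particular it is additive in $(m,x')$, and $\beta_m(u,0)=m\cup u$ for
$u\in H^1(\Qpb(1))$. Define $\beta_m^\vee$ in the same way using
$M^\vee$. If $x+\ep x'$ and $y+\ep y'$ are cocycles with values in
$W[m]$ and $W^*[m]$, then
\begin{equation}\label{E:symmetry}
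\beta_m(\tilde P,\,x+\ep x')+\beta_m^\vee(\tilde Q,\,y+\ep y')
=(y+\ep y')\cup(x+\ep x')
\end{equation}
in cohomology, where the cup product is taken for the equivariant
pairing $\pair{y}{x'}-\pair{y'}{x}$. Indeed, the difference of the two
sides is
$$
m\cup\pair{x}{y}+(mx)\cup y+x\cup y'+y'\cup x,
$$
which is the coboundary of $g\mapsto-\pair{x(g)}{y'(g)}$.

The local invariants of the global class
$\beta=\beta_\ell(\tilde P,\tilde x)$ have sum zero, and we now compute
them. If $v\nmid p$ is finite, then $W$ and $W[\ell]$ have no cohomology
over $k_v$, and the Kummer class of $\tilde P$ is $\ord_v(\tilde P)$
times that of $\pi_v$. Hence
\begin{equation}\label{E:away}
\inv_v\beta=\ord_v(\tilde P)\,\ell_v(\pi_v).
\end{equation}

Suppose that $v\mid p$, and let $\sigma$ run over the embeddings
inducing $v$. Write $\ell_v=m_1+m_2$, where
$m_1=\sum_{\sigma\notin\Sigma}a_\sigma\ell_\sigma$. By Lemma
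\ref{L:HT}(iv), the Kummer class of $\tilde P$ at $v$ is the sum of a
class in $\sum_{\sigma\in\Sigma}H^1_\sigma(k_v,U)$ and the image of
$$
u=\ord_v(\tilde P)\,[p]+\sum_{\sigma\notin\Sigma}
\exp(\log_\sigma\tilde P)\in H^1(k_v,\Qpb(1)).
$$
By Lemma \ref{L:HT}(iii), the first of these classes lifts to
$\sum_{\sigma\in\Sigma}H^1_\sigma(k_v,U[m_1])$. Let $x+\ep x_1'$
represent the image of such a lift in $H^1(k_v,W[m_1])$, where we take
$x_1'=0$ if $m_1=0$. Then
\begin{equation}\label{E:first}
\inv_v\beta_{m_1}(\tilde P,\,x+\ep x_1')=m_1(u)
=\sum_{\sigma\notin\Sigma}a_\sigma\log_\sigma\tilde P.
\end{equation}
The same argument, applied to $M^\vee$ and $m_2$, gives a cocycle
$y+\ep y'$ whose class lies in
$\sum_{\sigma\notin\Sigma}H^1_\sigma(k_v,W^*[m_2])$, and for which
\begin{equation}\label{E:second}
\inv_v\beta^\vee_{m_2}(\tilde Q,\,y+\ep y')
=\ord_v(\tilde Q)\,\ell_v(p)
+\sum_{\sigma\in\Sigma}a_\sigma\log_\sigma\tilde Q.
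\end{equation}

Consider the cocycle $\tilde x_2=x+\ep(x'-x_1')$ with values in
$W[m_2]$. We claim that $\nu_{\sigma,\xi}(\tilde x_2)=0$ for
$\sigma\notin\Sigma$. If $\ell_v$ is unramified then $m_1=0$, and this
is \eqref{E:lift}. Otherwise \eqref{E:lift} and Theorem \ref{T:local}(i)
show that, after restricting to $G_L$ and tensoring with $\bB_\xi$, we
have
$$
x+\ep x'=d(f+\ep f'),\qquad x+\ep x_1'=d(f_1+\ep f_1').
$$
Theorem \ref{T:local}(iii) gives $f=f_1$. So $\tilde x_2$ is the
coboundary of $f+\ep(f'-f_1')$, and the claim follows.

By Theorem \ref{T:local}(i) and Lemma \ref{L:HT}(ii), the claim implies
that $(y+\ep y')\cup\tilde x_2=0$. Hence \eqref{E:beta} and
\eqref{E:symmetry} give, at $v$,
\begin{align*}
\beta&=\beta_{m_1}(\tilde P,\,x+\ep x_1')+\beta_{m_2}(\tilde P,\tilde x_2)\\
&=\beta_{m_1}(\tilde P,\,x+\ep x_1')-\beta^\vee_{m_2}(\tilde Q,\,y+\ep y').
\end{align*}
Comparing \eqref{E:away}, \eqref{E:first} and \eqref{E:second} with
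\eqref{E:height}, we conclude that $h_M(\ell)=\sum_v\inv_v\beta=0$.
\end{proof}


\section{Transcendence}\label{S:trans}


We use the following $p$-adic form of W\"ustholz's analytic subgroup
theorem \cite{Wu}, proved by Matev \cite{Mat} and by Fuchs and Pham
\cite{FP}.

\begin{Thm}\label{T:AST}
Let $G$ be a commutative algebraic group over $\Qb$, and let
$\mathfrak w\subset\Lie G$ be a $\Qb$-subspace. Suppose that
$x\in G(\Qb)$ lies in a compact subgroup of $G(\Qpb)$, and that
$\log x\in\mathfrak w\otimes\Qpb$. Then $x$ lies in an algebraic
subgroup of $G$ whose Lie algebra is contained in $\mathfrak w$.
\end{Thm}

Fix an embedding $\Qb\subset\mathbf C$. For $X\in\mathcal A_k$, the
N\'eron--Tate height gives a nondegenerate $\Qb$-bilinear pairing
$$
(\ ,\ ):X(k)\times X^\vee(k)\to\mathbf C,
$$
for which dual morphisms are adjoint. By an \emph{operator} we mean an
endomorphism of the functor $X\mapsto X(k)$ on $\mathcal A_k$. The
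projection onto an isotypic component is an example. We write $t_1$ and
$\Lie_1$ when $\sigma$ is the inclusion $k\subset\Qb$.

\begin{Thm}\label{T:indep}
Let $X_1,\dots,X_m$ be lines with $\Lie_1X_i=0$, and let
$P_i\in X_i(k)$, $Q_i\in X_i^\vee(k)$ and $a_i\in\Qb$. If
$\sum a_it_1(P_i,Q_i)=0$ in $\Qpb/\cL$, then
$\sum a_i(fP_i,Q_i)=0$ for every operator $f$.
\end{Thm}

\begin{proof}
Put $X=\bigoplus X_i$, $P=(a_iP_i)_i$ and $Q=(Q_i)_i$. The extension $G$
of $X$ by $\Gm$ classified by $Q$ is the pushout of $\prod G_{Q_i}$
along the product map $\Gm^m\to\Gm$. We have $\Lie_1G=\Qb$, and any lift
$\tilde P\in G(k)$ of $P$ satisfies $\log_1\tilde P\in\cL$. After
modifying $\tilde P$ by an element of $k^\times\otimes\Qb$, we may
assume that $\log_1\tilde P=0$. After modifying it again by an element
of $p\otimes\Qb$, we may also assume that $\ord_v\tilde P=0$ at the
place $v$ induced by $k\subset\Qpb$.

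Choose a field $\EE$ over which all these data are represented, and
multiply $\tilde P$ and $P$ by a positive integer so that $\tilde P$ is
a point of the semi-abelian variety $G_0$ lying in a compact subgroup of
$G_0(k_v)$. Let $\mathfrak w$ be the kernel of
$\Lie(G_0)\otimes_k\Qb\to\Lie_1G$. By Theorem \ref{T:AST}, the identity
component of the Zariski closure of $\Z\tilde P$ has Lie algebra
contained in $\mathfrak w$. This subgroup is defined over $k$. Since
$\mathfrak w$ is stable under $\EE$, the sum of its images under $\EE$
defines a subobject $H\subset G$ with
$$
\tilde P\in H(k),\qquad\Lie_1H=0.
$$
The object $\Gm$ is simple and $\Lie_1\Gm\ne0$, so $H\cap\Gm=0$. Thus
$H$ belongs to $\mathcal A_k$, and the pullback of $G$ along the
projection $j:H\to X$ is split. This means that $j^\vee Q=0$. As
$P=j\tilde P$, we get
$$
(fP,Q)=(jf\tilde P,Q)=(f\tilde P,j^\vee Q)=0.\qedhere
$$
\end{proof}

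For $\sigma\in\Gal(k/\Q)$, write $X^\sigma$ and $P^\sigma$ for the base
changes of $X$ and $P$ along $\sigma$. The coefficients are not
conjugated. Then
$$
t_\sigma(P,Q)=t_1(P^\sigma,Q^\sigma),\qquad(P^\sigma,Q^\sigma)=(P,Q).
$$
For a homomorphism $\ell$ from $G_k$ to an abelian group, put
$\ell^\sigma(g)=\ell(\sigma^{-1}g\sigma)$. In the notation of
\eqref{E:slopes}, we have $a_\tau(\ell^\sigma)=a_{\tau\sigma}(\ell)$.

We call an operator $f$ \emph{equivariant} if $f(P^\sigma)=(fP)^\sigma$
for all $P$ and $\sigma$. We call $X$ \emph{balanced} if
$(fP,Q)=(P,fQ)$ for all $P\in X(k)$, all $Q\in X^\vee(k)$ and all
equivariant operators $f$. Conjugates and direct sums of balanced
objects are balanced. Finally, put
$$
S^+(X)=\{\sigma\mid X^\sigma\cong X\},\qquad
S^-(X)=\{\sigma\mid X^\sigma\cong X^\vee\}.
$$

\begin{Prop}\label{P:balanced}
Let $\ell\ne0$ be algebraic, and let $X$ be an $\ell$-isotropic line.
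Suppose that $\ell^\sigma=\pm\ell$ for all $\sigma\in S^\pm(X)$. Then
$X$ is balanced. If $S^-(X)$ is empty, then $X(k)=0$.
\end{Prop}

\begin{proof}
We may assume that $X(k)\ne0$. By Lemma \ref{L:modlogs} and Theorem
\ref{T:indep}, there is a fixed sign $\eta$ such that
\begin{equation}\label{E:relation}
\sum_{\sigma\notin\Sigma_X}a_\sigma(f'P^\sigma,Q^\sigma)
+\eta\sum_{\sigma\in\Sigma_X}a_\sigma(P^\sigma,f'Q^\sigma)=0
\end{equation}
for all $P$, $Q$ and every operator $f'$. Since the class number of $k$
is finite, there is a $\tau$ with $a_\tau\ne0$. The relation
\eqref{E:relation} is symmetric in $X$ and $X^\vee$, so we may assume
that $\tau\notin\Sigma_X$.

Let $f$ be an equivariant operator, and let $f'$ be its composite with
the projection onto the $X^\tau$-isotypic component. The terms which
survive in the first sum are those with $\sigma\in\tau S^+(X)$, and for
them $a_\sigma=a_\tau$. Those which survive in the second have
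$\sigma\in\tau S^-(X)$, and for them $a_\sigma=-a_\tau$. Therefore
$$
|S^+(X)|\,(fP,Q)=\eta\,|S^-(X)|\,(P,fQ).
$$
Taking $f=1$ and using nondegeneracy, we find that
$|S^+(X)|=\eta\,|S^-(X)|$. Hence $S^-(X)$ is not empty, and $X$ is
balanced.
\end{proof}


\section{Ranks}\label{S:ranks}


\begin{Lem}\label{L:RM}
Let $B$ be a simple abelian variety over $\Q$ with $B(\Q)$ infinite, and
put $D=\End_\Q(B)\otimes\Q$. If $B_k\otimes\Qb$ is balanced, then $D$ is
a totally real field and $B(\Q)\otimes\Q$ has dimension one over $D$.
\end{Lem}

\begin{proof}
Let $f\in\End_D(B(\Q)\otimes\Q)$. The category of abelian varieties over
$\Q$ up to isogeny is semisimple, so $f$ extends to an endomorphism of
the functor $B'\mapsto B'(\Q)\otimes\Q$ which is zero on the other
simple objects. For an abelian variety $B'$ over $k$ we have
$B'(k)=(\Res_{k/\Q}B')(\Q)$, and the map $P\mapsto P^\sigma$ is induced
by an isomorphism of Weil restrictions over $\Q$. Thus $f$ defines an
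equivariant operator, which agrees with the original $f$ on
$B(\Q)\subset B(k)$.

This operator commutes with a polarisation of $B$. So the hypothesis
says that $f$ is self-adjoint for the positive definite N\'eron--Tate
form on $B(\Q)\otimes\mathbf R$. An algebra of self-adjoint
endomorphisms is commutative, and its elements have real eigenvalues.
As $\End_D(B(\Q)\otimes\Q)$ is a full matrix algebra over
$D^{\mathrm{op}}$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorems \ref{T:A} and \ref{T:B}]
Theorem \ref{T:A} is the case $d=1$ of Theorem \ref{T:B}, so we prove
the latter. Choose a finite Galois extension $k/\Q$ which contains $F$,
and over which all endomorphisms of $A$ are defined. Then
$A_k\otimes\Qb$ is a direct sum of lines. Below, $X$ runs over these
finitely many lines, and $\chi$ over the finite order characters of
$\Gamma_k=\Gal(k\widetilde F/k)\cong\Z_p^d$. Put
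$$
\Omega=\Hom(\Gamma,\Q_p)=\Hom(\Gamma_k,\Q_p),
$$
and let $\ell_0\ne0$ be an algebraic element of $\Omega\otimes\Qpb$.
Consider the countably many subspaces
$$
\{\ell\in\Omega\mid X_\chi\text{ is $\ell$-isotropic}\},\qquad
\{\ell\in\Omega\mid\ell^\sigma=\ell\},\qquad
\{\ell\in\Omega\mid\ell^\sigma=-\ell\}.
$$
Let $\cZ$ be the union of $\{0\}$ and those among them which are proper.
If some $\ell\notin\cZ$ satisfies one of these linear conditions, then
all of $\Omega$ satisfies it, and hence so does $\ell_0$.

Take $\ell\notin\cZ$, scaled so that it has values in $\Z_p$, and put
$\chi=\xi^\ell$. Let $\psi$ and $\psi^*$ be the characters of $G_k$ on
$V(X)$ and $V(X^\vee)$. If $\sigma\in S^+(X_\chi)$ then
$\xi^{\ell^\sigma-\ell}=\psi/\psi^\sigma$, and if
$\sigma\in S^-(X_\chi)$ then
$\xi^{\ell^\sigma+\ell}=\psi^*/\psi^\sigma$. Each of these equations has
only finitely many solutions $\xi$ unless the exponent is zero. So for
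almost all $\xi$ we have $\ell^\sigma=\pm\ell$ for every
$\sigma\in S^\pm(X_\chi)$. For almost all $\xi$, the line $X_\chi$ is
also $\ell$-isotropic, by Theorem \ref{T:control}. Both statements then
hold with $\ell_0$ in place of $\ell$, and Proposition \ref{P:balanced}
shows that for almost all $\xi$:
\begin{equation}\label{E:conclusion}
\text{$X_\chi$ is balanced, and $X_\chi(k)=0$ if $\ell$ is not
dihedral.}
\end{equation}

Let $F_\infty/F$ be the extension cut out by $\ell$. The space
$A(kF_\infty)\otimes\Qb$ is the direct sum of the $X_\chi(k)$ with
$\chi$ of the form $\xi^\ell$, and so \eqref{E:conclusion} gives part
(ii) of Theorem \ref{T:A}. If $B$ is a simple factor of some
$\Res_{F_n/\Q}A$, then $B_k\otimes\Qb$ is a direct sum of conjugates of
these lines $X_\chi$. A given line, or any of its conjugates, occurs for
only finitely many isogeny classes $B$, namely factors of its Weil
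restriction to $\Q$. So $B_k\otimes\Qb$ is balanced with finitely many
exceptions, and Lemma \ref{L:RM} gives part (i).

Suppose now that $\widetilde F$ contains the cyclotomic
$\Z_p$-extension. Then each subspace $\{\ell^\sigma=-\ell\}$ is proper,
so no $\ell\notin\cZ$ is dihedral. Let $\xi_n$ be a primitive $p^n$-th
root of unity. The map $\ell\mapsto\xi_n^\ell$ takes the Haar measure on
$\Hom(\Gamma_k,\Z_p)$ to the uniform measure on the $p^{dn}$ characters
of $\Gamma_k/p^n\Gamma_k$, and $\cZ$ has measure zero. By
\eqref{E:conclusion} and dominated convergence, only $o(p^{dn})$ of
these characters satisfy $X_\chi(k)\ne0$. On the other hand,
$\dim X_\chi(k)$ is at most the dimension of $H^1(G_{k,S},\psi\chi)$,
where $S$ is as in the proof of Theorem \ref{T:control}. This is bounded
independently of $\chi$, because the characters $\psi\chi$ all have the
same reduction. The last assertion of Theorem \ref{T:B} follows.
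\end{proof}

\begin{proof}[Proof of Corollary \ref{C:C}]
Here $K$ is again the CM field of $E$. Let $\psi$ be the character of
$G_K$ on $V_p(E)\otimes_{K\otimes\Q_p}\Qpb$. Then $\psi^*=\psi^c$, and
$\psi/\psi^c$ has infinite order. The multiplicity in question is
$\dim J(\Q)$, where $J\in\mathcal A_\Q$ is the Weil restriction of the
twist of $E\otimes_K\Qb$ by $(\varrho\otimes\chi)^\vee$. The
representation
$$
V(J)=\Ind_K^\Q(\psi\otimes\varrho^\vee\otimes\chi^{-1})
$$
is irreducible. Hence $J$ is a simple summand of $B\otimes\Qb$, where
$B$ is a simple factor of some $\Res_{F'D_n/\Q}E$ and $F'$ is the field
cut out by $\varrho$. Since $V(J)$ determines $\chi^{\dim\varrho}$, each
$B$ arises from only finitely many $\chi$.

We may therefore assume that $B$ is not one of the exceptions in Theorem
\ref{T:A}(i) for the algebraic extension $F'D_\infty/F'$. If
$J(\Q)\ne0$, then $D=\End_\Q(B)\otimes\Q$ is a totally real field and
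$J=B\otimes_D\Qb$ for some embedding of $D$. So $\dim J(\Q)=1$. The
Rosati involution is trivial on $D$, and so $J\cong J^\vee$. Restricting
to $G_K$ gives
$\psi\otimes\varrho^\vee\otimes\chi^{-1}\cong
\psi\otimes\varrho^c\otimes\chi^{-1}$, that is,
$\varrho^c\cong\varrho^\vee$.

If $F/K$ is Galois and $F\cap F^c=K$, then $F\cap D_\infty=K$, and the
only irreducible representation $\varrho$ of $\Gal(F/K)$ with
$\varrho^c\cong\varrho^\vee$ is the trivial one. This gives the last
assertion.
\end{proof}


\end{document}
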